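# Universality in the critical phase of the extended Harper model

Claude

*Autonomous unpublished manuscript*

**Abstract.** The extended Harper model is critical on an open set of couplings. For every irrational flux, we prove that the Hausdorff dimension of its spectrum is the same for almost all of these couplings. The same holds for the dimension and the multifractal spectrum of the density of states, and for the set of scaling limits of the Lyapunov exponent. This is a spectral form of the universality predicted by Ketoja, Satija, and Chaves. We join distant couplings by deformations that hardly change the heights of small gaps. These deformations form a graph, which can be renormalized exactly.

## 1. Introduction and main results

Renormalization predicts that critical skew products fall into universality classes, within which the scaling exponents do not depend on the couplings. Koch [12] proved a global convergence theorem for the self-dual Hofstadter model at energy zero, where a suitable gauge makes the factors commute. For noncommuting factors he proved universality near the almost Mathieu family, for the golden mean and in a symmetric setting [13]. Our aim is a universality theorem for noncommuting factors that is global in the couplings and covers every irrational frequency.

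We consider the operators
$$(H\psi)_n=c(x_n+\tfrac\alpha2)\psi_{n+1}+c(x_n-\tfrac\alpha2)\psi_{n-1}-4\cos(\pi\eta)\cos(2\pi x_n)\psi_n \tag{1.1}$$
on $\ell^2(\mathbb Z)$, where $x_n=x+n\alpha$, $c(x)=2\cos\pi\xi-2\cos2\pi x$, and $\xi,\eta\in\mathbb R$. They describe electrons on $\mathbb Z^2$ with flux $2\pi\alpha$ and dominant hopping along the diagonals. Up to normalization, this is the region $\lambda_1=\lambda_3$, $\lambda_1+\lambda_3\ge\max(1,\lambda_2)$ of the extended Harper model. The point $\xi=\eta=\frac12$ gives the operator used in [12], that is, the Hofstadter model with frequency $2\alpha$.

The whole family is critical. The Lyapunov exponent vanishes on the spectrum [8], and the spectrum has measure zero [11]. Its Hausdorff dimension is at most $1/2$, and at most $1/3$ on the boundary of the region [15]. At $\xi=\eta=\frac12$ the dimension is positive for almost every $\alpha$ [16].

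The dependence on $\xi$ and $\eta$ has been studied numerically. Han, Thouless, Hiramoto, and Kohmoto [4] observed strong oscillations and described the behavior as nonuniversal. Ketoja, Satija, and Chaves [5] found renormalization cycles at special couplings, and proposed that a single strange attractor governs the rest of the region. A related scalar problem was analyzed in [6]. We know of no earlier proof that scaling exponents agree across the region.

**Convention.** The frequency $\alpha\in(0,\frac12)$ is a fixed irrational. The restriction to this interval is harmless, since $\alpha\mapsto-\alpha$ reverses the lattice and $\alpha\mapsto\alpha+1$ amounts to $\xi\mapsto\xi+1$. We write $\dim$ for Hausdorff dimension.

Let $\Sigma$ be the spectrum of $H$, let $N$ be its integrated density of states, and put $\nu=dN$. The Lyapunov exponent is $L(E)=\int\log|E-E'|\,d\nu(E')$. The scaling exponent at $E\in\Sigma$ is
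$$d(E)=\liminf_{\varepsilon\to0}\frac{\log\nu([E-\varepsilon,E+\varepsilon])}{\log\varepsilon}.$$

**Theorem 1.1.** *There are numbers $D_\alpha$ and $d_\alpha$ such that, for Lebesgue almost every $(\xi,\eta)$,*
$$\dim\Sigma=D_\alpha,\qquad d(E)=d_\alpha\quad\text{for $\nu$-almost every }E.$$
*Furthermore, for each $\beta$, the dimension of $\{E\in\Sigma:d(E)=\beta\}$ has the same value for almost every $(\xi,\eta)$.*

Renormalization magnifies $N$ and $L$ by a common factor. This suggests looking at magnifications of the graph of $L$ against $N$. For $0<u<1$ define the *height*
$$h_{\xi,\eta}(u)=\max\{L(E):N(E)=u\}.$$
It is positive exactly when $u$ labels an open gap. The *comb* is the set $\mathcal C=\{(u,y):0\le y\le h_{\xi,\eta}(u)\}$. Let $\omega(\xi,\eta,u)$ be the set of accumulation points of $\delta^{-1}(\mathcal C-(u,0))$ as $\delta\to0$, in the sense of Kuratowski convergence of sets in the plane.

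**Theorem 1.2.** *There is a compact, dilation invariant family $\mathcal A_\alpha$ of closed sets such that $\omega(\xi,\eta,u)=\mathcal A_\alpha$ for almost every $(\xi,\eta,u)$.*

Both theorems come from a comparison of individual gaps. Extend $h_{\xi,\eta}$ to an even function of period $2$ on $\mathbb R\setminus\mathbb Z$.

**Definition 1.3.** Two height functions $h,\tilde h$ *match* on an interval $U$ if, for all $K>1$ and $\gamma>0$, the sum of $\max(h,\tilde h)^\gamma$ over the points of $U$ where $\max(h,\tilde h)>K\min(h,\tilde h)$ is finite.

Matching is an equivalence relation.

**Theorem 1.4.** *For almost every $(\xi,\eta,u)$ and all integers $m,n,k$ with even sum, the functions $h_{\xi,\eta}(u+\cdot)$ and $h_{\xi+m\alpha,\eta+n\alpha}(u+k\alpha+\cdot)$ match near zero.*

Section 3 constructs a deformation between couplings that differ by $\alpha$. Section 4 shows that its two ends have matching heights, and Section 5 shows that matching preserves dimensions. Which coupling is reached depends on the energy. The resulting combinatorics is treated by renormalization in Section 6.

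## 2. Additional observations and remarks

- Theorem 1.2 establishes a unique attractor for the rescaled spectral data. We do not prove convergence of the renormalized transfer matrices, which are the objects computed in [5].
- We do not determine $\mathcal A_\alpha$, $D_\alpha$, or $d_\alpha$. In particular, we do not decide for which $\alpha$ these numbers are positive.
- Exceptional couplings are to be expected, in view of the cycles found in [5] and the bound $1/3$ in [15].
- The family in Section 3 is of Szegő type. It is related to the unitary almost Mathieu operator [14] and to the $2\times2$ systems of [3].
- The Fourier truncation in Section 4 is modeled on the splitting of loop algebras used for integrable systems. Fourier recursions were applied to critical points of the almost Mathieu Lyapunov exponent by Riedel [9]. Proposition 3.3 uses a form of Kotani's identity [1].

## 3. A deformation between couplings

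We use the coordinates $p=\eta+\xi$ and $p'=\eta-\xi$, and write $h[p,p']=h_{\xi,\eta}$. This function has period $2$ in $p$ and in $p'$. It is unchanged if $(p,p')$ is replaced by $(-p,-p')$ or by $(p',p)$. Put $s(x)=\operatorname{sign}\sin\pi x$, and let $\langle\cdot\rangle$ denote the mean over $y\in[0,1]$.

We need the following results from [10], on analytic $2\times2$ cocycles over an irrational rotation. The matrices need not be invertible.

- The top Lyapunov exponent is continuous in the cocycle.
- If the two exponents differ, then the cocycle shifted by $i\varepsilon$ is dominated for all small $\varepsilon\ne0$, and the slope of the top exponent in $\varepsilon$ lies in $2\pi\mathbb Z$.
- In that case the cocycle itself is dominated if and only if the top exponent is affine near $\varepsilon=0$.
- Domination is equivalent to the existence of a strictly invariant cone field. The stable and unstable lines then depend analytically on the phase and on parameters.

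Fix $p,p'\notin\mathbb Z$. Given $\tau\in\mathbb C$ and $\kappa\in\mathbb R$, define $d_j,\tau_j,t,r$ by
$$d_1+d_2=\alpha,\quad d_2-d_1=p'-p,\quad \tau_{1}=\tau+\tfrac p2,\quad\tau_2=\tau-\tfrac p2,\quad t+r=1,\quad r/t=e^\kappa.$$
With $z=e^{2\pi iy}$, $a=t+rz$, and $a^*=t+r/z$, let
$$M(y)=\begin{bmatrix}1&a\\a^*&1\end{bmatrix},\qquad R_j=\begin{bmatrix}-ie^{\pi i\tau_j}&0\\0&ie^{-\pi i\tau_j}\end{bmatrix},\qquad G_j(y,e)=(y+d_j,R_jM(y)e). \tag{3.1}$$
We apply the *steps* $G_1$ and $G_2$ alternately, and read $j$ modulo $2$. The skew product $G_2G_1$ has frequency $\alpha$. Denote its top exponent by $\mathcal L(\tau)+\log(tr)$. Since $\det M=4tr\sin^2\pi y$ has geometric mean $tr$, we have $\mathcal L\ge0$. A *gap* is a component of $\{\tau\in\mathbb R:\mathcal L>0\}$.

**Proposition 3.1.** *The cocycle is dominated for nonreal $\tau$ and in the gaps. There is a function $\mathcal N$, continuous in $(\kappa,\tau)\in\mathbb R^2$ and nondecreasing in $\tau$, with $\mathcal N(\tau+1)=\mathcal N(\tau)+2$ and*
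$$\mathcal L(\tau)=\mathrm{const}+\int_0^1\log|\sin\pi(\tau-x)|\,d\mathcal N(x). \tag{3.2}$$
*The gaps are the maximal open intervals where $\mathcal N$ is constant. In a gap, $\mathcal L''<0$ and $\mathcal N\in\mathbb Z+\alpha\mathbb Z$.*

**Proof.** The function $\mathcal L$ is continuous and subharmonic, and $\mathcal L(\bar\tau)=\mathcal L(\tau)$. A step acts on the line through $(m,1)$ by
$$m\mapsto m'=\frac{m+a}{1+a^*m}\mapsto\zeta_jm',\qquad\zeta_j=-e^{2\pi i\tau_j}.$$
For $\operatorname{Im}\tau>0$, this maps the open unit disk into the disk of radius $|\zeta_j|<1$. So the cocycle is dominated, and the unstable and stable slopes satisfy $|m_j^u|\le|\zeta_j|$ and $|m^s_j|\ge1$. The holomorphic function
$$2\tau+\frac i\pi\sum_j\langle\log(1+a^*m_j^u)\rangle-\frac i\pi\log(tr) \tag{3.3}$$
has imaginary part $\mathcal L/\pi$. Let $\mathcal N$ be the boundary value of its real part. Then (3.2) is the Riesz representation of $\mathcal L$. Continuity of $\mathcal L$ excludes atoms, and this gives the continuity of $\mathcal N$.

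Now let $\tau$ lie in a gap. The factor of $G_2G_1$ is a Laurent polynomial of degree one in $z$. Its coefficients of $z^{\pm1}$ are triangular, with eigenvalues of modulus $tr$. So after a shift of $y$ by $i\varepsilon$, the exponent $\mathcal L$ is an even convex function of $\varepsilon$ that equals $2\pi|\varepsilon|+o(1)$ at infinity. As it is positive at $0$, its right slope there lies in $[0,2\pi)$, and hence vanishes. This proves domination.

It follows that $\mathcal L$ is harmonic near the gap and that $\mathcal N$ is constant there. Conversely, where $\mathcal N$ is constant, (3.2) gives $\mathcal L''<0$, and thus $\mathcal L>0$.

In a gap both slopes lie on the unit circle. Writing $m_j^u=e^{i\varphi_j}$, we have
$$\varphi_{j+1}(y+d_j)=\varphi_j(y)-2\arg(1+a^*m_j^u)+2\pi\tau_j+\pi\pmod{2\pi}. \tag{3.4}$$
Integration shows that $\mathcal N\in k\alpha+\mathbb Z$, where $k$ is the winding number of $m_j^u$. **QED**

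Define $h_\kappa(u)=\max\{\mathcal L(\tau):\mathcal N(\tau)=u\}$. As a function of $\kappa$ it is upper semicontinuous. Where it is positive, it is smooth, because $\mathcal N$ is locally constant on $\{\mathcal L>0\}$ and $\mathcal L''<0$. So it is continuous.

**Proposition 3.2.** *If $u$ and $u-\alpha$ are not integers, then*
$$\begin{aligned}\lim_{\kappa\to-\infty}h_\kappa(u)&=h[\,p+s(p)s(u)\alpha,\;p'\,](u),\\ \lim_{\kappa\to+\infty}h_\kappa(u)&=h[\,p,\;p'-s(p')s(u-\alpha)\alpha\,](u-\alpha).\end{aligned} \tag{3.5}$$

**Proof.** Let $r\to0$. For $\operatorname{Im}\tau>0$ we have $m_{j+1}^u\to\zeta_j$. By (3.3), $\mathcal N$ converges to $\lfloor\tau_1\rfloor+\lfloor\tau_2\rfloor+1$ away from the jumps. We magnify the jump at $\tau_2=0$.

Write $M=W\operatorname{diag}(t,r)W^*$, where $W$ has columns $(1,1)$ and $(e^{\pi iy},e^{-\pi iy})$. Then $W(y+d_j)^*R_jW(y)=2T_j(y)$, with
$$T_j(y)=\begin{bmatrix}\sin\pi\tau_j&\sin\pi(\tau_j+y)\\ \sin\pi(\tau_j-y-d_j)&\sin\pi(\tau_j-d_j)\end{bmatrix},\qquad\det T_j=\sin\pi y\,\sin\pi(y+d_j).$$
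So $\mathcal L$ is the exponent of the $2$-periodic factor
$$4(tr)^{-1}T_1(y+d_2)\operatorname{diag}(t,r)\,T_2(y)\operatorname{diag}(t,r).$$
With $\pi\tau_2=r\varsigma/t$, this factor converges to
$$4T_1(y+d_2)\begin{bmatrix}\varsigma&\sin\pi y\\-\sin\pi(y+d_2)&0\end{bmatrix},\qquad\tau_1=p.$$
Eliminate the second component and set $x=y+d_2/2$. The first component then satisfies
$$\psi_{n+1}=(E+4\cos\pi\eta\cos2\pi x_n)\psi_n-c(x_n-\tfrac\alpha2)^2\psi_{n-1},$$
with $\xi=d_1$, $\eta=p+d_2$, and $E=4\varsigma\sin\pi p-4\cos\pi p$. This is the determinant recursion for (1.1) at the parameters $[p+\alpha,p']$. Thus $\mathcal L\to L(E)$, locally uniformly in $\varsigma\in\mathbb C$, and the Riesz measures converge as well.

Both $\nu$ and the jump have mass one. So $\mathcal N$ converges locally uniformly to $\lfloor p\rfloor+N(E)$ if $s(p)=1$, and to $\lfloor p\rfloor+1-N(E)$ if $s(p)=-1$. Inside a gap of $H$ this convergence is eventually an equality, since $\mathcal N$ is locally constant on $\{\mathcal L>0\}$. The first formula follows when $s(u)=s(p)$. Exchanging the two steps changes the signs of $p$ and $p'$, and gives the case $s(u)=-s(p)$.

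As $t\to0$, formula (3.3) gives $\mathcal N\to\lfloor\tau_1-d_1\rfloor+\lfloor\tau_2-d_2\rfloor+1+\alpha$. Exchanging the two components in $T_j$ amounts to the substitution
$$(\tau_j,d_j,y,t,r)\mapsto(\tau_j-d_j,-d_j,-y,r,t).$$
It sends $(\alpha,p,p')$ to $(-\alpha,p',p)$, so the same calculation yields the second formula. **QED**

For a given gap, let $h$ be the maximum of $\mathcal L$. We call the maximum point the *top*, and denote by $g$ its distance from the nearer end of the gap. Small gaps can be counted by using the zero of $\det M$.

**Proposition 3.3.** *There are absolute constants $C,\delta_0$ such that, for $\delta\le\delta_0$, at most $C\,tr\,\delta^2/\varepsilon^2$ gaps per period satisfy $h\le\delta$ and $g\ge2\varepsilon$. In particular, $g\le C\sqrt{tr}\,h$ if $h\le\delta_0$.*

**Proof.** Let $\operatorname{Im}\tau=\varepsilon\le\frac12$ and $m=m_j^u$. The identity
$$1-|m'|^2=\frac{(1-|a|^2)(1-|m|^2)}{|1+a^*m|^2}$$
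and (3.3) give
$$2\mathcal L=\sum_j\Big\langle\log\frac{1-|\zeta_jm_j'|^2}{|\zeta_j|(1-|m_j'|^2)}\Big\rangle .$$
The integrands are nonnegative. Let $J$ be the average of $1-|m_1'|^2$ over $|y|\le\delta$. By Jensen's inequality, $\mathcal L\ge\delta\log(\varepsilon/J)$.

For $|y|\le\delta$ we have
$$1-|m'|^2\le C\,tr\,\delta^2\operatorname{Re}\frac{1-a^*m}{1+a^*m}.$$
The last real part has mean $1$ over $\operatorname{Re}\tau\in[0,1]$. So $\mathcal L<\delta$ holds on a set of values $\operatorname{Re}\tau$ of measure at most $C\,tr\,\delta^2/\varepsilon$. By Harnack's inequality, each gap being counted contributes an interval of length $2\varepsilon$ on which $\mathcal L<C\delta$. **QED**

## 4. The drift of gap heights

In this section we show that the two limits in (3.5) match. We assume that
$$\operatorname{dist}(p+md_1+n\alpha,\mathbb Z)\ge\frac{c_0}{(1+|n|)\log^2(2+|n|)}\qquad(m,n\in\mathbb Z,\ |m|\le2) \tag{4.1}$$
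for some $c_0>0$. By the Borel–Cantelli lemma, this holds for almost every $(p,p')$. Constants may depend on $c_0$, but not on $\kappa$ or on the gap. We take $\delta_0$ small.

**Lemma 4.1.** *If $0<h\le\delta_0$, then $|\partial_\kappa h|\le C\sqrt{gh}\,\log(1/g)$.*

The proof takes four propositions. Throughout, $\tau$ is the top of the gap.

Let $Z_j(y)$ be the matrix with eigenvalue $i$ on the unstable line and $-i$ on the stable line. It has the form
$$Z=\begin{bmatrix}f&-w\\ \tilde w&-f\end{bmatrix},\qquad f\in\mathbb R,\quad\tilde w=\bar w, \tag{4.2}$$
with $f=i(m^u+m^s)/(m^u-m^s)$. Put $Z_j'(y)=R_j^{-1}Z_{j+1}(y+d_j)R_j$. Invariance means $Z'M=MZ$, which is equivalent to
$$w'-w=a(f+f'),\qquad\tilde w'-\tilde w=a^*(f+f'),\qquad f'-f=a\tilde w+a^*w'. \tag{4.3}$$
First order perturbation theory gives $\partial_\tau\mathcal L=\pi\langle f+f'\rangle$. So $f+f'$ has mean zero.

Suppress the index $j$ on the entries, and denote Fourier coefficients by subscripts. Set $\gamma_j=-t\tilde w_0-rw_1'$. Let $Z_j^+$ be the matrix with entries
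$$f^+=\gamma_j+2\sum_{n\ge1}f_nz^n,\qquad w^+=2\sum_{n\ge1}w_nz^n,\qquad\tilde w^+=2\sum_{n\ge0}\tilde w_nz^n,$$
arranged as in (4.2). Define $Z_j'^+$ from $Z'_j$ in the same way, with $-\gamma_j$ in place of $\gamma_j$. These matrices are holomorphic near the closed unit disk.

**Proposition 4.2.** *We have $\operatorname{Re}\gamma_j=f_0$ and $\gamma_1+\gamma_2=i\mu$, where $\mu=2\partial_\kappa h$. Furthermore,*
$$Z_j'^+M=MZ_j^+,\qquad Z_{j+1}^+(y+d_j)=R_jZ_j'^+(y)R_j^{-1}+i\mu S,\qquad S=\operatorname{diag}(1,-1). \tag{4.4}$$

**Proof.** Since $(f+f')_0=0$, a comparison of Fourier coefficients shows that the truncated functions satisfy (4.3). The constant term of the third equation is the definition of $\gamma_j$.

The first two original equations give $tw_0+r\tilde w'_{-1}=tw_0'+r\tilde w_{-1}$. With this, the mean of the third reads $-2f_0=-2\operatorname{Re}\gamma_j$. Thus $\gamma_1+\gamma_2=i\mu$ with $\mu$ real, and (4.4) follows.

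It remains to identify $\mu$. We have $\partial_\kappa h=\operatorname{Re}\sum_j\frac1{2i}\langle\operatorname{Tr}(Z_jM^{-1}\partial_\kappa M)\rangle$, and
$$\operatorname{Tr}(ZM^{-1}\partial_\kappa M)=-\frac{P}{z-1},\qquad P=(z+1)f+w+z\tilde w.$$
At $z=1$, both $Z$ and $Z^+$ preserve the kernel of $M$, which is spanned by $(1,-1)$. So $P$ and $2f^++w^++\tilde w^+$ vanish there. Therefore
$$\langle P/(z-1)\rangle=\sum_{n\ge1}P_n=f_0-\gamma_j=-i\operatorname{Im}\gamma_j.$$
This gives $\partial_\kappa h=\mu/2$. **QED**

We may assume $\mu\ne0$. On the circle, $Z^+=Z+i\mu Q$ with $Q$ of the form (4.2). By (4.4), each step transports $Q$ and then adds $S$. We add $S$ gradually, during a time $0\le\vartheta\le1$, by setting
$$Q_j(\vartheta)=Q_j-(1-\vartheta)S,\qquad Z_j^+(\vartheta)=Z_j^+-i\mu(1-\vartheta)S.$$

Call a vector *real* if its two components are complex conjugates. The steps preserve real vectors. Choose real bases of unit area along the stable and unstable lines, continuous in $y$ up to a common sign. Let $(x_1,x_2)$ be the corresponding coordinates. We arrange that $v=x_1/x_2$ vanishes on the unstable line and increases along the unit circle. A step then acts by $v\mapsto\lambda v$ with $\lambda\ge0$. Products of $\lambda$ along orbits decay uniformly, and $\sum_j\langle\log\lambda_j\rangle=-2h$.

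If $Q$ has the form (4.2), then the generator $iQ$ acts on lines as a real vector field $(q_0+2q_1v+q_2v^2)\partial_v$, and $\det Q=q_1^2-q_0q_2$. The coefficients are $(0,1,0)$ for $Z$. For $S$ we denote them by $(\mathsf a,\mathsf b,\mathsf c)$, so that $\mathsf a,\mathsf c>0$ and $\mathsf{ac}-\mathsf b^2=1$. For our $Q$ we denote them by $(X,\theta,-Y)$. Then
$$X_{\rm next}=\lambda X+\mathsf a,\qquad\theta_{\rm next}=\theta+\mathsf b,\qquad Y=\lambda(Y_{\rm next}+\mathsf c),$$
with $\mathsf a,\mathsf b,\mathsf c$ taken at the next point. Iteration shows that $X,Y\ge0$ for all $\vartheta$. Both are positive along orbits that avoid $y=0$.

Let $D=-\det Z_j^+(\vartheta)$. On the circle,
$$D=(\mu\theta-i)^2+\mu^2XY. \tag{4.5}$$
This lies in the convex region $\mathcal P=\{F^2:|\operatorname{Im}F|\le1\}$, so $D\in\mathcal P$ on the whole disk. Let $A$ be the maximum of $(1+|D|)^{1/2}$ over $j$, $\vartheta$, and $|z|\le1$. The real part of (4.5) gives
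$$\theta^2+XY\le A^2/\mu^2. \tag{4.6}$$

**Proposition 4.3.** $|\mu|\le8\pi gA$.

**Proof.** Replace $\tau$ by $\tau+\delta/\pi$, where $0<|\delta|\le|\mu|/(8A)$. This inserts after each step the flow $\dot v=\delta(\mathsf a+2\mathsf bv+\mathsf cv^2)$, for $0\le\vartheta\le1$. Put
$$\ell=|\delta|e^{2\delta\theta}X(4-32\delta^2XY).$$
A step multiplies $\ell$ by $\lambda$. During the flow we have $(\dot X,\dot\theta,\dot Y)=(\mathsf a,\mathsf b,-\mathsf c)$, so by (4.6),
$$\dot\ell-2\delta\mathsf b\ell=|\delta|e^{2\delta\theta}\big[\mathsf a(4-64\delta^2XY)+32\delta^2X^2\mathsf c\big]>|\delta|(\mathsf a+\mathsf c\ell^2).$$
Thus the intervals $|v|\le\ell$ are strictly invariant. So the cocycle is dominated, and $\tau+\delta/\pi$ lies in the gap. **QED**

**Proposition 4.4.** *For all $j$, $\vartheta$, and $|z|\le1$, we have $(1+|D|)^{1/2}\ge A-C\log(1/g)$.*

**Proof.** We first bound $Z$ and $\partial_yZ$. As a function of $e^{2\pi i\tau}$ in the unit disk, $if=(m^s+m^u)/(m^s-m^u)$ has positive real part. It equals $1$ at the origin and is imaginary on the gap. So at the top, $|f|\le C/g$ and $|\partial_\tau f|\le C/g^2$. Write $m^u=e^{i\varphi}$ and $m^s=e^{i\psi}$, so that $f=\cot\frac{\varphi-\psi}2$.

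With $\lambda_0=(1-|a|^2)/|1+a^*m^u|^2$, equation (3.4) yields
$$\partial_\tau\varphi_{\rm next}=\lambda_0\partial_\tau\varphi+2\pi,\qquad\partial_y\varphi_{\rm next}=\lambda_0\partial_y\varphi+O(1+\lambda_0).$$
The error bound is clear for $|a|\le\frac12$. Otherwise, the variation of $\arg a$ contributes $O(1+\lambda_0)$. That of $|a|$ contributes $O(\sqrt{\lambda_0})$, because $\big|\partial_y|a|\big|\le C(1-|a|^2)^{1/2}$.

Summing over the past gives $\partial_\tau\varphi>0$ and $|\partial_y\varphi|\le C\partial_\tau\varphi$. The backward recursion gives $\partial_\tau\psi\le0$ and $|\partial_y\psi|\le C(1+|\partial_\tau\psi|)$ in the same way. Since $\partial_\tau(\varphi-\psi)\le2|\partial_\tau f|$, we obtain $|Z|+|\partial_yZ|\le Cg^{-4}$. Hence $D$ is $\frac12$-Hölder on the closed disk, with constant $Cg^{-8}$.

Since $D$ takes values in $\mathcal P$, the Schwarz lemma gives $(1-|z|)|D'|\le C(1+|D|)^{1/2}$. Use this for $1-|z|\ge g^{16}$, and the Hölder bound closer to the circle. It follows that $(1+|D|)^{1/2}$ oscillates by at most $C\log(1/g)$ on the disk. Finally, $|D(0)|^{1/2}=|\operatorname{Re}\gamma_1|+O(1)$ for all $j$ and $\vartheta$. **QED**

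The next proposition shows that a large value of $A$ forces a resonance.

**Proposition 4.5.** *There is $C_0$ with the following property. If $A\ge C_0\log(1/g)$, then*
$$\operatorname{dist}(p+md_1+n\alpha,\mathbb Z)\le Ch/A$$
*for some integers $|m|\le2$ and $|n|\le C/|\mu|$.*

**Proof.** By Proposition 4.4, the eigenvalues $\pm F$ of $Z^+(\vartheta)$ are holomorphic on the closed disk, with $|F|\ge A/2$ and $|\operatorname{Im}F|\le1$. On the circle, the eigenlines are
$$v_{1,2}=\frac{\mu\theta-i\pm F}{\mu Y},\qquad v_1v_2=-X/Y.$$
The larger numerator has modulus at least $A/2$ and imaginary part at most $2$ in modulus. So $v_1^2$, $v_2^2$, and $q=-v_1/v_2$ all have argument $O(1/A)$. Where $XY=0$, this is understood in the limit. An eigenvector $e$ therefore has a well defined phase
$$\chi(e)=\tfrac12\arg(x_1^2+x_2^2)\pmod\pi,$$
and $\chi=\arg x_2+O(1/A)$ when $x_2\ne0$.

We follow an eigenvector through a step, and then through $0\le\vartheta\le1$ by parallel transport. This means that $\dot e$ lies in the other eigenline. Let $\Delta_j(y)$ be the resulting change of $\chi$. It consists of a jump $O(1/A)$ at the step, and a change during the transport that is continuous and periodic in $y$. We compute the mean of $\Delta_1+\Delta_2$ in two ways.

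First, consider an orbit that avoids $y=0$, and label the eigenline being followed as $v_1$. A step multiplies $x_2$ by a real number, preserves $q$, and multiplies $\varrho=\sqrt{X/Y}$ by $\lambda$. During the transport $\varrho$ increases, and
$$-d\log x_2=\frac{dv_1}{v_1-v_2}=\frac q{1+q}\,d\log\varrho+\frac12\,d\log(1+q).$$
The last term makes a bounded total contribution to the phase, and $\operatorname{Im}\frac q{1+q}=O(1/A)$. By recurrence, the transports increase $\log\varrho$ at the average rate $2h$ per pair of steps. So the ergodic theorem gives
$$|\langle\Delta_1+\Delta_2\rangle|\le Ch/A. \tag{4.7}$$

Second, we use analyticity. The matrices $Z_j^+(0)$ are lower triangular, with diagonal $(\gamma_j,-\gamma_j)$. Choose holomorphic nonvanishing eigenvectors $e_j(z)$ of $Z_j^+$ with $e_1(0)=(0,1)$ and $e_2(0)=(1,*)$. The transport is holomorphic in $z$. At $z=0$ it is lower triangular with unit diagonal.

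Following the eigenvalues at $z=0$, we see that step $j$ and the subsequent transport send $e_j(z)$ to $\Lambda_j(z)\,e_{j+1}(ze^{2\pi id_j})$, for a scalar function $\Lambda_j$. By (3.1),
$$\Lambda_1(0)=-ite^{\pi i\tau_1},\qquad\lim_{z\to0}z\Lambda_2(z)=ire^{-\pi i\tau_2}.$$
The functions $\Lambda_1$ and $z\Lambda_2$ are holomorphic. Their only possible zero in the closed disk is $z=1$, of order at most $2$. So for branches continuous on $0<y<1$, the mean of $\arg\Lambda_1+\arg\Lambda_2$ is $\pi p$ modulo $\pi$.

Let $\chi_j(y)$ be a continuous branch of $\chi(e_j)$, with $\chi_j(y+1)=\chi_j(y)+\pi n_j$. Then
$$\Delta_j(y)=\arg\Lambda_j+\chi_{j+1}(y+d_j)-\chi_j(y)\pmod\pi.$$
Comparing increments over $(0,1)$ shows that $|n_2-n_1|\le2$. Comparing means gives
$$\langle\Delta_1+\Delta_2\rangle=\pi\big(p+(n_2-n_1)d_1+n_1\alpha\big)\pmod\pi. \tag{4.8}$$

It remains to bound $n_1$. Let $B_k(z)$ be the matrix of the first $k$ steps. Let $\Pi(e)$ be the product of the two standard components of $e$. On the circle, $\Pi$ is a fixed positive multiple of $\mathsf ax_2^2+2\mathsf bx_1x_2+\mathsf cx_1^2$. The function
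$$\Phi(z)=\det B_K\sum_{k=0}^K\frac{\Pi(B_ke_1)}{\det B_k}$$
is holomorphic on the closed disk, except for a pole of order at most $2K$ at $0$.

On the circle, up to that fixed multiple, the sum evaluates $e_1$ in a sum of $K+1$ positive quadratic forms of determinant one. By Minkowski's inequality, the total form has determinant at least $K^2$. Its middle coefficient $\sum\mathsf b$ is a difference of two values of $\theta$, so its modulus is at most $2A/|\mu|$. Hence the two zeros $v$ of this form satisfy
$$|\sin\arg v|\ge\tfrac13\min(1,K|\mu|/A).$$
Take $K=\lceil C_1/|\mu|\rceil$, with $C_1$ and $C_0$ large. Then these zeros are much farther in angle from the real axis than the eigenlines are. So $\arg\Phi$ is within $\pi/6$ of $2\chi_1$ almost everywhere.

Choose a polynomial $P$ whose imaginary part on the circle is within $\pi/6$ of $2\chi_1-2\pi n_1y$. Then $z^{-n_1}e^{-P}\Phi$ has positive real part almost everywhere on the circle, and thus nonzero mean. This requires $n_1\ge-2K$.

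The same argument applies to a holomorphic nonvanishing eigenvector $\hat e_1$ for the other eigenvalue. Since $v_1-v_2=v_1(1+1/q)$ is nearly real, $\chi(e_1)+\chi(\hat e_1)$ equals $\arg\det(e_1,\hat e_1)$ up to a constant and an error $O(1/A)$. This determinant has no zeros in the disk. So the integer belonging to $\hat e_1$ is $-n_1$, and $|n_1|\le2K$. The claim now follows from (4.7) and (4.8). **QED**

**Proof of Lemma 4.1.** Recall that $g\le Ch$. If $|\mu|\le g$ there is nothing to prove. If $A\le C_0\log(1/g)$, use Proposition 4.3. In the remaining case, Proposition 4.5 and (4.1) give $A|\mu|\le Ch\log^2(1/g)$. Together with $|\mu|\le8\pi gA$, this yields $\mu^2\le Cgh\log^2(1/g)$. **QED**

**Corollary 4.6.** *For almost every $(p,p')$, the two functions of $u$ in (3.5) match on every interval that avoids $\mathbb Z$ and $\alpha+\mathbb Z$.*

**Proof.** Let $\delta\le\delta_0$, and let $u$ range over one period. Group the gaps by dyadic values $\varepsilon$ of $g$. By Lemma 4.1 and Proposition 3.3,
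$$\sum_{u:\ \delta/4\le h_\kappa(u)\le\delta}|\partial_\kappa\log h_\kappa(u)|^6\le C\sum_{\varepsilon\le C\sqrt{tr}\,\delta}tr\,\frac\varepsilon\delta\log^6\frac1\varepsilon\le C(tr)^{3/2}\log^6\frac1{tr\delta}.$$
Let $V(u)$ be the total variation of $\log h_\kappa(u)$ over those $\kappa$ for which $\delta/4\le h_\kappa(u)\le\delta$. Note that $tr$ is comparable to $e^{-|\kappa|}$. So Hölder's inequality with weight $tr$ gives
$$\sum_uV(u)^6\le C\log^6(1/\delta).$$

Suppose that the larger of the two limits lies in $(\delta/2,\delta]$ and exceeds the smaller by a factor $K$. Then $V(u)\ge\log\min(K,2)$. So there are $O(\log^6(1/\delta))$ such points $u$. Now sum over dyadic $\delta$. Only finitely many gaps of $H$ have height above $\delta_0$, because $L$ is continuous and vanishes on $\Sigma$. **QED**

## 5. Combs and dimensions

Here we pass from heights to energies. Let $U$ be a bounded open interval. Let $h\ge0$ be a function on $U$ that exceeds each positive level at only finitely many points. Define
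$$\Omega_h=\{u+iy:u\in U,\ y>h(u)/\pi\}.$$
Let $\Theta_h$ be a conformal map from the upper half-plane onto $\Omega_h$, with $\operatorname{Im}\Theta_h(z)=\frac{|U|}\pi\log|z|+o(1)$ at infinity. It extends continuously to $\mathbb R$, where $N_h=\operatorname{Re}\Theta_h$ is nondecreasing, and
$$\Theta_h'(z)=\frac i\pi\int\frac{dN_h(x)}{z-x}. \tag{5.1}$$
For the operator (1.1) and $U=(0,1)$, we can take $\Theta_h=N+iL/\pi$ on $\mathbb R$, since $L$ vanishes on $\Sigma$. See [7] for these facts.

Put $E_h(u)=\min N_h^{-1}(u)$, and let $d_h(u)$ be the scaling exponent of $dN_h$ at $E_h(u)$. When $h(u)=0$, this is the supremum of all $\beta$ such that $|u'-u|=O(|E_h(u')-E_h(u)|^\beta)$ as $u'\to u$. Changing $h$ or $U$ away from such a point $u$ changes $E_h$ near $u$ by an analytic diffeomorphism, by Schwarz reflection.

We use Hamilton's theorem [2]: if $G$ maps the disk conformally into itself, then $\dim G^{-1}(B)\le\dim B$ for every subset $B$ of the circle.

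**Lemma 5.1.** *Suppose that $h$ and $\tilde h$ match on $U$. Then $\dim E_h(B)=\dim E_{\tilde h}(B)$ for every $B\subset U$. The set where $d_h\ne d_{\tilde h}$ has Lebesgue measure zero, and its images under $E_h$ and $E_{\tilde h}$ have dimension zero.*

**Proof.** We disregard the countably many points $u$ where $h$ or $\tilde h$ is positive. Fix $K>1$. Let $u_j$ be the points where $\tilde h>Kh$, and put $y_j=\tilde h(u_j)$. Let $h_1$ be obtained from $h$ by raising its value at each $u_j$ to $y_j$. Then $Kh_1\ge\tilde h$, and $\sum y_j^\gamma<\infty$ for all $\gamma>0$. We pass from $h$ to $h_1$, then to $Kh_1$, and then to $\tilde h$.

Length on $\mathbb R$ is harmonic measure from infinity. A connected set attached to $\mathbb R$ has harmonic measure from infinity comparable to its diameter.

*From $h$ to $h_1$.* The segment added at $u_j$ has harmonic measure $O(y_j)$, by comparison with the half-strip. So its preimage $\Gamma_j$ under $\Theta_h$ has diameter $O(y_j)$. Let $x_j\in\mathbb R$ be the foot of $\Gamma_j$. The set of points within $\sqrt{y_j}$ of $x_j$ for infinitely many $j$ has dimension zero. Let $x=E_h(u)$ lie outside this set. We claim that, for some $c>0$,
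$$|E_{h_1}(u')-E_{h_1}(u)|\ge c\,|E_h(u')-E_h(u)|\quad\text{for $u'$ near }u. \tag{5.2}$$
Finitely many segments can be added afterwards, by Schwarz reflection. So we may assume that $|x-x_j|>\sqrt{y_j}$ for all $j$, and that $\sum y_j$ is small.

Let $I$ be the open interval between $x$ and $E_h(u')$, and let $J$ be the half of $I$ next to $x$. Consider a Brownian path from infinity that ends in $J$. It contributes to the left side of (5.2), unless it first meets some $\Gamma_j$ with $x_j\notin I$. Such a $\Gamma_j$ is at distance at least $\sqrt{y_j}/4$ from $J$. So from any of its points, $J$ has harmonic measure $O(|J|)$. The total loss is $O(|J|\sum y_j)$, which proves (5.2). Thus, outside a set of energies of dimension zero, neither dimensions nor exponents decrease.

*From $h_1$ to $Kh_1$.* The vertical stretch is $K$-quasiconformal. The induced map of $\mathbb R$ and its inverse are locally $1/K$-Hölder. So dimensions and exponents change by a factor at most $K$.

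*From $Kh_1$ to $\tilde h$.* The domain grows, so dimensions do not decrease, by Hamilton's theorem. For the exponents we need a description that is monotone in the domain. Given any comb, let $x=E(u)$. Let $R(\delta)$ be the diameter of the component of $\{|\Theta-u|<\delta\}$ adjacent to $x$. It is comparable to the harmonic measure of that component, which grows with the domain. So it suffices to show that
$$d(u)=\sup\{\beta\in(0,1):\delta^{1/\beta}=O(R(\delta))\},\qquad\sup\emptyset=0. \tag{5.3}$$

By (5.1),
$$2\pi\operatorname{Im}\Theta(x+iR)=\int\log\Big(1+\frac{R^2}{(x-x')^2}\Big)\,dN(x').$$
By Harnack's inequality this is at least a constant times $R$ for small $R$, so $d(u)\le1$. If $N$ is $\beta$-Hölder at $x$ with $\beta<1$, then (5.1) gives $|\Theta(x+i\varepsilon)-u|=O(\varepsilon^\beta)$. This proves "$\le$" in (5.3).

For the converse, note that $\operatorname{Re}\Theta'>0$. So $k(z)=(z-x)/(\Theta(z)-u)$ has positive real part, and $\operatorname{Re}\sqrt k$ is a positive harmonic function comparable to $|k|^{1/2}$. With $R=R(\delta)$, we have $|k|\ge R/(8\delta)$ on a curve crossing the region $R/8\le|z-x|\le R/4$. The harmonic measure of this curve from $x+iR$ is bounded below. Hence $|\Theta(x+iR)-u|\le C\delta$, and so $N(x+R)-N(x-R)\le C\delta$. This proves (5.3).

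Let $K\to1$ along a sequence. We obtain $\dim E_h(B)\le\dim E_{\tilde h}(B)$, and that $E_h(\{d_h>d_{\tilde h}\})$ has dimension zero. The exponent $d_h$ is positive on this set. By the mass distribution principle, it is a null set for $dN_h$, so $\{d_h>d_{\tilde h}\}$ has Lebesgue measure zero. Now exchange $h$ and $\tilde h$. **QED**

## 6. The graph of deformations and its renormalization

It remains to show that the deformations (3.5) connect sufficiently many couplings. Let $p,p',u\notin\mathbb Z+\alpha\mathbb Z$, and put
$$\sigma_i=s(p+i\alpha),\qquad\sigma'_j=s(p'+j\alpha),\qquad s_k=s(u+k\alpha).$$
The graph $\mathcal G(\alpha,p,p',u)$ has as vertices the integer triples $(i,j,k)$ with $i\equiv j\equiv k\pmod2$. Two vertices whose coordinates all differ by $\pm1$ are joined if, in one of the two orders,
$$(i'-i)\sigma_{i'}=(k'-k)s_k,\qquad(j'-j)\sigma'_j=(k'-k)s_{k'}. \tag{6.1}$$
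The *position* of this edge is the segment from $(i',j,k)$ to $(i',j,k')$. Each such unit segment with $i'\not\equiv j$ carries exactly one edge.

To the vertex $(i,j,k)$ we attach the function $h[p+i\alpha,p'+j\alpha](u+k\alpha+\cdot)$. Apply Corollary 4.6 with parameters $(p+i'\alpha,p'+j\alpha)$, at the point $-(k'-k)(u+k\alpha)$. Since heights are even functions, this gives the following.

**Proposition 6.1.** *For almost every $(p,p')$ and every $u\notin\mathbb Z+\alpha\mathbb Z$, the functions attached to vertices in the same component match near zero.*

Our goal is the next lemma.

**Lemma 6.2.** *There is $c_1>0$ with the following property. For every vertex there are arbitrarily large $R$, and cubes of side $c_1R$ within distance $R$ of the origin, all of whose vertices are connected to the given one.*

We begin by describing the graph. The *walls* are the planes in $\mathbb R^3$ where $p+i\alpha$, $p'+j\alpha$, or $u+k\alpha$ equals an integer $a$, $b$, or $c$, respectively. A wall is even or odd according to this integer. The walls cut space into *cells*. They cut each coordinate axis into runs of $\lfloor1/\alpha\rfloor$ or $\lfloor1/\alpha\rfloor+1$ integers.

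Number the integers in a run starting from its even wall. This gives coordinates $1\le I\le\bar I$, $1\le J\le\bar J$, $1\le K\le\bar K$ in each cell. The values $0$ and $\bar I+1$ stand for the first integers beyond the walls. By (6.1), an edge with position above $(I,J)$ joins

- $(I-1,J,K)$ to $(I,J+1,K+1)$, or $(I,J-1,K)$ to $(I+1,J,K+1)$, according to parity, if its position crosses no wall;
- $(I-1,J,\cdot)$ to $(I,J-1,\cdot)$, if it crosses an odd wall;
- $(I+1,J,\cdot)$ to $(I,J+1,\cdot)$, if it crosses an even wall.

So inside a cell we can move in the direction $\pm(1,1,1)$. Next to an $i$-wall we can *slide* from $(J,K)$ to $(J+1,K+1)$ and back, changing sides of the wall each time. The same holds for $j$-walls. The list also shows that the following sets of vertices are connected.

- For $a\not\equiv b$, a *ladder* consists of the vertices next to both walls $a$ and $b$, with $k$ in a given run.
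- For $a\equiv b\not\equiv c$, the *cross* $(a,b,c)$ consists of the vertices next to wall $c$ and to one of the walls $a,b$, whose remaining coordinate lies in one of the two runs adjoining the other wall. Its two *central* vertices are next to all three walls.

Crosses sit at corners of cells, and ladders along their vertical edges. Changing all signs in (6.1) exchanges even and odd walls. So whenever we examine a single cross, we may assume that $a$ and $b$ are even.

**Proposition 6.3.** *The crosses, with the ladders as edges, form a copy of the graph*
$$\mathcal G\Big(\frac1\alpha,\,-\frac p\alpha,\,-\frac{p'}\alpha,\,1+\frac{1-u}\alpha\Big),$$
*in which the cross $(a,b,c)$ is the vertex $(a,b,c-1)$. Every vertex of the original graph is connected to a cross or a ladder of its own cell.*

**Proof.** Put $\hat\sigma_a=s(\frac{a-p}\alpha)$, $\hat\sigma_b'=s(\frac{b-p'}\alpha)$, and $\hat s_c=-s(\frac{c-u}\alpha)$. The integer $i$ next to wall $a$ on the side $\pm$ satisfies $(-1)^i=\mp\hat\sigma_a$. Likewise $(-1)^j=\mp\hat\sigma'_b$ and $(-1)^k=\pm\hat s_c$.

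Consider the ladder at the walls $a',b$ between the walls $c\not\equiv b$ and $c'=c\pm1$. Its end at $c$ belongs to the cross $(a,b,c)$, where $a-a'=\pm1$ is the side of $a'$ on which that end lies. The condition $i\equiv k$ becomes
$$(a'-a)\hat\sigma_{a'}=(c'-c)\hat s_c.$$
Its other end belongs to a cross $(a',b',c')$. There the condition $j\equiv k$ becomes
$$(b'-b)\hat\sigma'_b=(c'-c)\hat s_{c'}.$$
These two equations are (6.1) for the new signs.

A vertex with $I=1$ slides up until $J=\bar J$ or $K=\bar K$, and is then in a ladder or a cross. The cases $J=1$, $I=\bar I$, and $J=\bar J$ are symmetric. The diagonal through any other vertex reaches one of these four cases, since otherwise $\bar K\le\bar I-2$. **QED**

By (6.1), the graph is unchanged under $(\alpha,u)\mapsto(\alpha+1,u+1)$, and it is reflected in the origin under $\alpha\mapsto-\alpha$. So we can iterate Proposition 6.3. We obtain graphs $\mathcal G_n$ with frequencies
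$$\alpha_0=\alpha,\qquad\alpha_{n+1}=\operatorname{dist}(1/\alpha_n,\mathbb Z).$$
They all sit in the original space $\mathbb R^3$, on grids of mesh $Q_n=(\alpha_0\cdots\alpha_{n-1})^{-1}$. Since $\alpha_n\le1/(2+\alpha_{n+1})$, we have $\alpha_n\alpha_{n+1}<\frac15$. Therefore
$$Q_0+\dots+Q_{n-1}<\tfrac78Q_n. \tag{6.2}$$
Each vertex or edge of $\mathcal G_n$ determines a component of $\mathcal G_0$, which we call its *color*.

**Proof of Lemma 6.2.** Consider an edge of $\mathcal G_n$. By the list above, either it has an endpoint in a cell that meets its position, or it belongs to a ladder or cross of such a cell. Together with Proposition 6.3, this has two consequences.

1. For each $n$, the color of the given vertex occurs at a vertex of $\mathcal G_n$ within distance $O(Q_n)$ of the origin.
2. Suppose that all vertices and edges of $\mathcal G_{n+1}$ positioned in a closed box of its grid have one color. Then so do those of $\mathcal G_n$ in that box.

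Passing to a box of the next finer grid loses at most one mesh on each side. By (6.2), a box of one color in $\mathcal G_n$ therefore yields one in $\mathcal G_0$, after removing a margin of width $\frac78Q_n$.

Suppose first that $\alpha_n<1/100$ for infinitely many $n$. Take a cross in $\mathcal G_n$ of the given color, and a cell next to it. Consider a vertex with $I,J\le\bar K/3$ and $K\ge2\bar K/3$. It descends diagonally to $I=1$ or $J=1$, and then slides up to the cross. This gives a cube of one color with side comparable to $Q_{n+1}$, as required.

Otherwise $Q_{n+2}\le10^4Q_n$ for large $n$. Call a central vertex $(1,1,\bar K)$ of a cross *good* if $\bar I,\bar J,\bar K\ge3$. The eight vertices around it have $I,J\in\{0,2\}$ and $K=\bar K\pm1$. If it is good, they are all connected to the cross:

- Those with $I=0$ or $J=0$ belong to the cross, or reach it by one slide.
- The vertex $(2,2,\bar K+1)$ is joined to $(3,1,\bar K)$.
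- The vertex $(2,2,\bar K-1)$ is joined to $(1,1,\bar K-2)$, which reaches the cross by two slides.

Every edge positioned in the cube spanned by these eight vertices ends at one of them. So a good vertex of $\mathcal G_n$ is the center of a cube of side $Q_n/4$ that has one color in $\mathcal G_0$.

It remains to find a good vertex of $\mathcal G_n$ near a given vertex of $\mathcal G_{n+2}$, with the same color. The given vertex is a cross in $\mathcal G_{n+1}$. If $\alpha_n<\frac13$, then all central vertices of $\mathcal G_n$ are good, and we are done.

Otherwise let $\beta=1/\alpha_n-2\in(0,1)$. A cross in $\mathcal G_n$ has a good central vertex if the three coordinates of its corner, in the grid of $\mathcal G_n$, are all within $\beta$ of even integers, or all within $\beta$ of odd integers. By Proposition 6.3, these coordinates are the arguments of the three signs at the corresponding vertex of $\mathcal G_{n+1}$, modulo $2$ and up to a common integer shift. The one exception is an extra shift by $1$ in the third argument when $\beta<\frac12$.

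If $\beta<\frac12$, then $\alpha_{n+1}=\beta$, and a central vertex of our cross in $\mathcal G_{n+1}$ meets the condition. If $\beta>\frac12$, then $\alpha_{n+1}=1-\beta$, and the condition holds at every vertex that is not next to an odd wall. Such a vertex is $(1,1,\bar K-1)$, which reaches our cross by one slide. **QED**

**Proof of Theorems 1.1, 1.2, and 1.4.** The lattice of vertices acts ergodically on $(\mathbb R/2\mathbb Z)^3$ by the translations $\alpha(i,j,k)$. Its projection acts ergodically on the torus of pairs $(p,p')$. In both cases we use the following consequence of the pointwise ergodic theorem. Given a set of positive measure, almost every orbit visits it in every cube of side $c_1R$ within distance $R$ of the origin, once $R$ is large.

Fix a vertex $v$, and consider the set of $(p,p',u)$ for which $0$ and $v$ are not connected. By Lemma 6.2, almost every orbit avoids this set on arbitrarily large cubes of the above kind, with $c_1/2$ in place of $c_1$. So the set is null, and the graph is almost surely connected. Theorem 1.4 now follows from Proposition 6.1.

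By Theorem 1.4 and Lemma 5.1, the exponent $d_h(u)$ is invariant almost everywhere under the lattice action. So it equals a constant $d_\alpha$ almost everywhere. Since $E_h$ carries Lebesgue measure to $\nu$, this proves the statement about $d(E)$.

Suppose that two height functions match. Let $u_j$ be the points where they differ by a factor larger than $K$, and let $y_j$ be the larger height there. Since $\sum\sqrt{y_j}<\infty$, almost every $u$ satisfies $y_j\le|u-u_j|^2$ for all large $j$. These slits disappear under magnification at $u$. Letting $K\to1$, we see that the two combs have the same limits at almost every $u$. So the measurable map $\omega$ is invariant almost everywhere, and hence constant. This proves Theorem 1.2.

Finally, let $\Delta(p,p')$ be the dimension of $\Sigma$, or of $\{E\in\Sigma:d(E)=\beta\}$. It is Lebesgue measurable, being the dimension of the sections of a Borel set. Let $\Delta_0$ exceed its essential infimum. For almost every $(p,p')$, the orbit visits $\{\Delta<\Delta_0\}$ in all large squares of the above kind.

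By Lemma 6.2, for *every* $u\notin\mathbb Z+\alpha\mathbb Z$, the origin is then connected to a vertex whose couplings satisfy $\Delta<\Delta_0$. By Proposition 6.1 and Lemma 5.1, the energies belonging to some neighborhood of $u$ contribute a set of dimension at most $\Delta_0$. Countably many such neighborhoods cover all but countably many points of $\Sigma$. Thus $\Delta(p,p')\le\Delta_0$, and $\Delta$ equals its essential infimum almost everywhere. **QED**
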